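\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_p}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ev}{\mathrm{ev}}

\title[Localization on loop spaces and free actions]
{Localization on free loop spaces and the rank of free actions on
products of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The rank conjecture predicts that $r\le k$ whenever $G=(\Z/p)^r$ acts
freely on a product $X$ of $k$ spheres. We prove this for every prime and
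for spheres of arbitrary dimensions, under one cohomological hypothesis on
the action: for each $g$ in a generating set of $G$, the top mod $p$ class
of $X/G$ pulls back nontrivially to the space of loops with monodromy $g$.
The hypothesis holds, for instance, if $g$ is equivariantly homotopic to
the identity. The proof rests on a Smith inequality, with control of
degrees, for the rotation action on a free loop space. We do not prove the
conjecture without the hypothesis.
\end{abstract}

\maketitle

\section{Introduction and Motivation}

P.\,A.~Smith showed that $\Z/p\times\Z/p$ cannot act freely on a sphere
\cite{smith}. On the other hand, $(\Z/p)^k$ acts freely on any product of
$k$ spheres of odd dimension. The following problem, which grew out of the
work of Conner \cite{conner} and Heller \cite{heller} on two spheres,
asserts that one can do no better.

\medskip
\noindent{\bf Rank conjecture.}
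{\em If $(\Z/p)^r$ acts freely on $X=S^{n_1}\times\dots\times S^{n_k}$,
then $r\le k$.}
\medskip

For spheres of equal dimension this was proved by Carlsson
\cite{carlsson} when the action on homology is trivial. Adem and Browder
\cite{ab} removed that assumption, apart from a few cases at $p=2$.
Okutan and Yal\c{c}{\i}n \cite{oy} treated spheres whose dimensions are
large compared with their differences. At the prime $2$, the conjecture
follows from VandeBogert's recent work on Carlsson's conjecture \cite{vdb}.
For odd primes and unrestricted dimensions, two results set the stage.

\medskip
\noindent{\bf Large primes} (\cite{hanke}){\bf .}
{\em The rank conjecture holds if $p>3\dim X$.}

\medskip
\noindent{\bf Torus actions} (\cite{ah}){\bf .}
{\em If a torus of rank $r$ acts on $X$ with finite stabilizers, then
$r\le k$.}
\medskip

The second statement gives the conjecture at every prime, provided that
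$(\Z/p)^r$ is the $p$-torsion subgroup of a torus acting on $X$. Both
proofs use commutative cochain models, which exist rationally and for large
$p$. This suggests a {\em question:} at a fixed prime, can the extension to
a torus be replaced by a condition visible in mod $p$ cohomology? We show
that it can.

Let $G=(\Z/p)^r$ act freely on a closed manifold $X$ of dimension $d$ which
is homotopy equivalent to a product of $k$ spheres of positive dimension.
Put $Y=X/G$. For $g\in G$ consider the space
\[
Q_g=\{\omega:[0,1]\to X \mid \omega(1)=g\,\omega(0)\}/G
\]
of loops in $Y$ with monodromy $g$. It maps to $Y$ by evaluation at $0$.
We call $g$ {\em untwisted} if the pullback
\[
H^d(Y;\F)\longrightarrow H^d(Q_g;\F)
\]
is nonzero. Our results are the following.

\begin{enumerate}[(I)]
\item A Smith inequality for the free loop space of a finite complex. It
bounds the Betti numbers, up to degree $n$, of the loops whose $p$-th
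iterate is contractible by those of the contractible loops up to degree
$pn+O(1)$ (Theorem \ref{smith.thm}).
\smallskip
\item A lower bound for the growth of mod $p$ loop space homology in terms
of a homological version of the Gottlieb group (Theorem \ref{growth.thm}).
\smallskip
\item For every free action as above, the untwisted elements form a
subgroup of $G$ of rank at most $k$ (Theorem \ref{main.thm}). In
particular, $r\le k$ if $G$ is generated by untwisted elements.
\end{enumerate}

Statement (III) is sharp, and it involves no condition on $p$, on $k$ or on
the dimensions. It falls short of the full conjecture, because free actions
with twisted elements exist. Section \ref{remarks.sec} explains where the
method stops.

Several ingredients have antecedents. The classes constructed in Section
\ref{loc.sec} are equivariant $p$-th powers for a product of the kind
studied by Goresky and Hingston \cite{gh}. Seidel \cite{seidel} and
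Shelukhin and Zhao \cite{sz} used equivariant powers to prove Smith
inequalities in Floer theory, and Kaledin's Cartier isomorphism
\cite{kaledin} is an algebraic counterpart. Lemma \ref{equal.lem} amounts
to multiplication by a unit for the Chas--Sullivan product \cite{cs}. The
strategy of bounding a rank by comparing an object with one of its cyclic
powers appears in \cite{walker} and \cite{vdb}.

\section{Conventions and Notation}

\subsection*{Conventions}
The prime $p$ is arbitrary. Chains, homology and cohomology are singular,
with coefficients in $\F$. A manifold is called orientable if it is
orientable over $\F$. A {\em finite space} is a connected space with the
homotopy type of a finite CW complex. Closed connected topological
manifolds are finite spaces \cite{west}. Every finite space is homotopy
equivalent to an open subset of some $\R^e$, namely an open regular
neighborhood of a finite polyhedron.

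\subsection*{Notation}
For a space $Z$ we put
\[
\beta(Z;n)=\sum_{i\le n}\dim H^i(Z)\ \in\ \{0,1,2,\dots,\infty\}.
\]
The free loop space of $Y$ is $LY=\mathrm{Map}(\R/\Z,Y)$, and
$\ev:LY\to Y$ is evaluation at $0$. For $\gamma\in\pi_1(Y)$, we write
$L_\gamma Y$ for the component given by the conjugacy class of $\gamma$.
Thus $L_1Y$ consists of the contractible loops. The fibre of
$\ev:L_1Y\to Y$ is the identity component $\Omega_1Y$ of the based loop
space, that is, the loop space of the universal cover.

We write $C$ for the cyclic group of order $p$, and $H^*_C$ for Borel
equivariant cohomology. The group $C$ acts on $LY$ by rotation through
$1/p$, and on $p$-fold products by cyclic permutation. For each $i\ge0$ we
fix a generator $w_i$ of the one-dimensional space $H^i(BC)$. The product
$w_iw_j$ is nonzero if $j$ is even or $p=2$. In particular,
\begin{equation}\label{w.eq}
w_i\,w_{(p-1)j}\neq 0\qquad\text{for all } i,j\ge 0 .
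\end{equation}
If $C$ acts trivially on $Z$, then $H^*_C(Z)=H^*(BC)\otimes H^*(Z)$.

\section{Extending classes from the fixed loops}\label{loc.sec}

The map $\iota:LY\to LY$ given by $\iota(\sigma)(t)=\sigma(pt)$ identifies
$LY$ with the fixed set of $C$. For finite $C$-complexes, the localization
theorem says that a class on the fixed set extends equivariantly after
multiplication by a class from $BC$. We need such a statement for $LY$,
with a bound on the degree of the extension. It will come from Steenrod's
external power, whose relevant property is this.

\begin{lem}[\protect{\cite[Chapter VII]{se}}]\label{steenrod.lem}
Let $Z$ be a space and let $\Delta:Z\to Z^p$ be the diagonal. To each
$a\in H^j(Z)$ there is associated a class $P(a)\in H^{pj}_C(Z^p)$ such that
\[
\Delta^*P(a)\equiv \lambda_j\, w_{(p-1)j}\otimes a
\quad \bmod\ H^*(BC)\otimes H^{>j}(Z),
\]
where $\lambda_j\in\F^\times$ depends only on $j$. \hfill$\square$
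\end{lem}

\begin{prop}\label{extend.prop}
Let $Y$ be an open subset of $\R^e$. For each $a\in H^j(LY)$ there is a
class $\Phi(a)\in H^{pj+(p-1)e}_C(LY)$ such that
\[
\iota^*\Phi(a)\equiv \mu_j\, w_{(p-1)(j+e)}\otimes a
\quad \bmod\ H^*(BC)\otimes H^{>j}(LY),
\]
where $\mu_j\in\F^\times$ depends only on $j$ and $e$.
\end{prop}

\begin{proof}
Let $U\subset LY$ be the set of loops $\sigma$ such that, for every
$i\in\Z/p$, the straight segment joining $\sigma(i/p)$ to
$\sigma((i+1)/p)$ lies in $Y$. It is open and $C$-invariant. For
$\sigma\in U$, let $c_i(\sigma)$ be the loop which runs along
$\sigma|_{[i/p,(i+1)/p]}$ during the first half of the time and returns
along the segment during the second half. Rotating $\sigma$ through $1/p$
shifts the index $i$ by one. Hence
\[
c=(c_i)_{i\in\Z/p}:U\longrightarrow (LY)^p
\]
is equivariant.

Let $V$ be the quotient of $(\R^e)^p$ by the diagonal. It is a real
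representation of $C$ of dimension $(p-1)e$. For odd $p$ it is a sum of
nontrivial complex characters, and for $p=2$ it is a sum of sign
representations. So it has a Thom class
$\tau\in H^{(p-1)e}_C(V,V\setminus0)$, and its Euler class $\epsilon$ is a
nonzero multiple of $w_{(p-1)e}$. Consider the equivariant map
\[
\delta:LY\to V,\qquad \sigma\mapsto\big[(\sigma(i/p))_{i\in\Z/p}\big],
\]
and put $K=\delta^{-1}(0)$. The set $K$ is closed in $LY$ and contained in
$U$. By excision, restriction gives an isomorphism
\[
H^*_C(LY,LY\setminus K)\simeq H^*_C(U,U\setminus K).
\]
The product $c^*P(a)\cup\delta^*\tau$ belongs to the group on the right.
We define $\Phi(a)$ to be the image in $H^*_C(LY)$ of the corresponding
class on the left.

The image of $\iota$ lies in $K$, so $\delta\circ\iota$ is the zero map.
Moreover $c\circ\iota=\Delta\circ\kappa$, where $\kappa:LY\to LY$ appends a
constant path to a loop. Since $\kappa$ is homotopic to the identity,
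\[
\iota^*\Phi(a)=\Delta^*P(a)\cup\epsilon .
\]
The assertion now follows from Lemma \ref{steenrod.lem} and \eqref{w.eq}.
\end{proof}

\section{A Smith inequality for free loop spaces}

\begin{thm}\label{smith.thm}
Let $Y$ be homotopy equivalent to a connected open subset of $\R^e$. Then,
for every $n\ge0$,
\[
\sum_{[\gamma]\,:\ \gamma^p=1}\beta(L_\gamma Y;\,n)\ \le\
\beta\big(L_1Y;\ pn+(p-1)e\big).
\]
The sum runs over the conjugacy classes of elements of order dividing $p$
in $\pi_1(Y)$.
\end{thm}

\begin{proof}
Both sides are homotopy invariant, so we may take $Y$ open in $\R^e$. Put
$m=pn+(p-1)e$ and
\[
F=\iota^{-1}(L_1Y)=\bigsqcup_{[\gamma]\,:\ \gamma^p=1}L_\gamma Y .
\]
Let $(a_\alpha)$ be a finite linearly independent family of homogeneous
classes in $H^*(F)$, of degrees $j_\alpha\le n$. Extend them by zero to
$LY$, and set
\[
b_\alpha=w_{p(n-j_\alpha)}\cdot\Phi(a_\alpha)\big|_{L_1Y}\ \in\ H^m_C(L_1Y).
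\]
By Proposition \ref{extend.prop} and \eqref{w.eq}, in $H^*(BC)\otimes H^*(F)$
we have
\[
\iota^*b_\alpha\equiv\nu_\alpha\, w_{m-j_\alpha}\otimes a_\alpha
\quad\bmod\ H^*(BC)\otimes H^{>j_\alpha}(F),
\qquad \nu_\alpha\in\F^\times .
\]

We claim that the $b_\alpha$ are linearly independent. Suppose that
$\sum t_\alpha b_\alpha=0$ is a nontrivial relation, and let $j$ be the
least $j_\alpha$ with $t_\alpha\ne0$. Apply $\iota^*$ and take the component
in $H^{m-j}(BC)\otimes H^j(F)$. This gives
$\sum_{j_\alpha=j}t_\alpha\nu_\alpha a_\alpha=0$, a contradiction. It
follows that
\[
\beta(F;n)\le\dim H^m_C(L_1Y).
\]

Rotations are homotopic to the identity, so $C$ acts trivially on
$H^*(L_1Y)$. The Serre spectral sequence of the Borel construction
therefore has $E_2=H^*(BC)\otimes H^*(L_1Y)$. In total degree $m$ this has
dimension $\beta(L_1Y;m)$, which bounds $\dim H^m_C(L_1Y)$.
\end{proof}

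\section{Split elements and the growth of loop space homology}

Theorem \ref{smith.thm} can be iterated as soon as the components on its
left side have the homology of $L_1Y$. We now give a condition for this.

By a {\em local system} on a finite space $Y$ we mean a functor from the
fundamental $\infty$-groupoid of $Y$ to the derived $\infty$-category of
$\F$. We denote the constant system $\F$ by $\one$. For a local system
$\cE$, the groups $H_*(Y;\cE)$ and $H^*(Y;\cE)$ are computed by its homotopy
colimit and homotopy limit. In particular, $H^0(Y;\cE)$ is the group of
homotopy classes of maps $\one\to\cE$.

For $\gamma\in\pi_1(Y)$, let $\cC_\gamma$ be the local system of chains on
the fibres of $\ev:L_\gamma Y\to Y$. Then
$H_*(Y;\cC_\gamma)=H_*(L_\gamma Y)$, and the augmentation
$\cC_\gamma\to\one$ induces $\ev_*$. If $\gamma$ is central, each fibre is
a single component of a based loop space. For central $\gamma$ and
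$\gamma'$, concatenation and reversal of loops give maps
\begin{equation}\label{concat.eq}
\cC_\gamma\otimes\cC_{\gamma'}\to\cC_{\gamma\gamma'},\qquad
\cC_\gamma\to\cC_{\gamma^{-1}},
\end{equation}
compatible with the augmentations.

\begin{dfn}
An element $\gamma\in\pi_1(Y)$ is {\bf split} if it is central and the
augmentation $\cC_\gamma\to\one$ has a section up to homotopy. We write
$J_p(Y)$ for the set of split elements.
\end{dfn}

The constant loops show that $1$ is split. By \eqref{concat.eq}, $J_p(Y)$
is then a subgroup of the center of $\pi_1(Y)$. It contains the Gottlieb
group \cite{gottlieb}, which consists of those $\gamma$ for which the
fibration $L_\gamma Y\to Y$ itself has a section.

\begin{lem}\label{equal.lem}
If $\gamma$ is split, then $H_*(L_\gamma Y)\simeq H_*(L_1Y)$ as graded
vector spaces.
\end{lem}

\begin{proof}
Let $s:\one\to\cC_\gamma$ be a section, and form the composite
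\[
\cC_1=\cC_1\otimes\one\xrightarrow{\ \mathrm{id}\otimes s\ }
\cC_1\otimes\cC_\gamma\longrightarrow\cC_\gamma .
\]
Let $y\in Y$. The fibre of $L_\gamma Y$ over $y$ is connected and $s_y$ has
augmentation $1$, so $s_y$ is the homology class of a single loop. On the
homology of the stalks at $y$, the composite is thus concatenation with one
loop, which is an isomorphism. Hence the composite is an equivalence of
local systems. Now take homology over $Y$.
\end{proof}

On a manifold, splitting is detected in a single degree.

\begin{lem}\label{criterion.lem}
Let $Y$ be a closed connected orientable manifold of dimension $d$, and let
$\gamma\in\pi_1(Y)$ be central. Then $\gamma$ is split if and only if
$\ev_*:H_d(L_\gamma Y)\to H_d(Y)$ is nonzero.
\end{lem}

\begin{proof}
Cap product with the fundamental class gives maps
\[
H^i(Y;\cE)\longrightarrow H_{d-i}(Y;\cE),
\]
natural in the local system $\cE$. When the stalks of $\cE$ have homology
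in a single degree, these are isomorphisms by Poincar\'e duality with local
coefficients. By the five lemma the same holds when the stalks have
homology in finitely many degrees. Since $Y$ is a finite space, each of the
two groups depends only on a bounded Postnikov range of $\cE$. So the maps
are isomorphisms for every $\cE$.

Applied to the augmentation, this identifies $\ev_*$ in degree $d$ with
\[
H^0(Y;\cC_\gamma)\longrightarrow H^0(Y;\one)=\F .
\]
The latter map is nonzero exactly when the augmentation has a section.
\end{proof}

\begin{thm}\label{growth.thm}
Let $Y$ be a finite space, homotopy equivalent to an open subset of $\R^e$.
Suppose that $J_p(Y)$ contains a subgroup isomorphic to $(\Z/p)^s$.
\begin{enumerate}[(i)]
\item For every $j\ge0$ we have
$\beta\big(L_1Y;(p^j-1)e\big)\ge p^{sj}$.
\smallskip
\item If $\beta(\Omega_1Y;n)=O(n^\ell)$ for some $\ell\ge0$, then
$s\le\ell$.
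\end{enumerate}
\end{thm}

\begin{proof}
The $p^s$ elements of the subgroup are central, so they lie in distinct
conjugacy classes. Theorem \ref{smith.thm} and Lemma \ref{equal.lem} give
\[
p^s\,\beta(L_1Y;n)\le\beta\big(L_1Y;\,pn+(p-1)e\big)
\qquad\text{for all } n\ge0 .
\]
If $n=(p^j-1)e$, then $pn+(p-1)e=(p^{j+1}-1)e$. Since $\beta(L_1Y;0)=1$,
assertion (i) follows by induction on $j$.

For (ii), replace $Y$ by a finite CW complex, with $N$ cells. The $E_1$
term of the Serre spectral sequence of $\Omega_1Y\to L_1Y\to Y$ has one
copy of $H^*(\Omega_1Y)$ for each cell. Therefore
\[
\beta(L_1Y;n)\le N\,\beta(\Omega_1Y;n).
\]
Together with (i), this shows that $p^{sj}=O(p^{\ell j})$ as $j\to\infty$.
Hence $s\le\ell$.
\end{proof}

\section{Free actions on products of spheres}

In this section $X$ is a closed manifold of dimension $d$, homotopy
equivalent to $S^{n_1}\times\dots\times S^{n_k}$ with all $n_i\ge1$. The
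group $G=(\Z/p)^r$ acts freely on $X$, and $Y=X/G$. No assumption is made
about the action on homology. The manifold $Y$ is orientable: for $p=2$
this is automatic, and for odd $p$ the group $G$ preserves the orientation
of $X$.

Let $a$ be the number of indices with $n_i=1$, and put $\pi=\pi_1(Y)$. The
covering $X\to Y$ gives an exact sequence
\[
1\longrightarrow\Z^a\longrightarrow\pi\xrightarrow{\ q\ }G\longrightarrow1 .
\]
The space $Q_g$ of the Introduction is the union of the components
$L_\gamma Y$ with $q(\gamma)=g$.

\begin{lem}\label{image.lem}
The set of untwisted elements of $G$ equals $q(J_p(Y))$.
\end{lem}

\begin{proof}
If $\gamma$ is split, then $q(\gamma)$ is untwisted by Lemma
\ref{criterion.lem}. Conversely, let $g$ be untwisted. Then there is
$\gamma\in q^{-1}(g)$ such that $H_d(L_\gamma Y)\to H_d(Y)$ is nonzero. By
the same lemma, it is enough to prove that $\gamma$ is central.

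The image of $\pi_1(L_\gamma Y)$ in $\pi$ is the centralizer $Z$ of
$\gamma$. So $L_\gamma Y\to Y$ lifts to the connected covering $Y_Z\to Y$
defined by $Z$, and $H_d(Y_Z)\to H_d(Y)$ is nonzero. A connected noncompact
$d$-manifold has no homology in degree $d$, and a finite covering
multiplies the fundamental class by its degree. Hence $[\pi:Z]$ is finite
and prime to $p$.

Conjugation by $\gamma$ is then an automorphism of $\Z^a$ which fixes a
subgroup of finite index pointwise. Such an automorphism is the identity,
so $Z$ contains $\Z^a$. Consequently $[\pi:Z]$ divides $|G|=p^r$, and
$Z=\pi$.
\end{proof}

\begin{thm}\label{main.thm}
The untwisted elements form a subgroup of $G$ of rank at most $k$. In
particular, if $G$ is generated by untwisted elements, then $r\le k$.
\end{thm}

\begin{proof}
Put $J=J_p(Y)$. By Lemma \ref{image.lem}, the untwisted elements form the
subgroup $q(J)$, which is a quotient of $J/pJ$. The group $J$ is abelian
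and $J\cap\Z^a$ has finite index in it. So $J$ is finitely generated, of
free rank at most $a$. If $(\Z/p)^s$ is its subgroup of elements of order
dividing $p$, then
\[
\dim_{\F}J/pJ\le a+s .
\]

The universal cover of $Y$ is homotopy equivalent to the product of the
$k-a$ spheres with $n_i\ge2$. Therefore $\Omega_1Y$ has Poincar\'e series
\[
\prod_{n_i\ge2}\frac1{1-t^{\,n_i-1}},
\]
and $\beta(\Omega_1Y;n)\le(n+1)^{k-a}$. Theorem \ref{growth.thm} gives
$s\le k-a$. Thus $q(J)$ has rank at most $k$.
\end{proof}

The hypothesis can be checked geometrically, one generator at a time.

\begin{cor}\label{geometric.cor}
Suppose that every $g$ in some generating set of $G$ satisfies one of the
following conditions.
\begin{enumerate}[(a)]
\item The map $g:X\to X$ is $G$-homotopic to the identity.
\smallskip
\item There are a closed connected orientable $d$-manifold $X'$ with a
$G$-action, and a $G$-map $\varphi:X'\to X$ of nonzero degree mod $p$, such
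that $g\varphi$ is $G$-homotopic to $\varphi$.
\end{enumerate}
Then $r\le k$.
\end{cor}

\begin{proof}
Condition (a) is the case $\varphi=\mathrm{id}$ of (b). Under (b), the
action on $X'$ is free, and $\varphi$ is the pullback along $X\to Y$ of a
map $\bar\varphi:X'/G\to Y$. The two maps have the same degree mod $p$. A
$G$-homotopy from $\varphi$ to $g\varphi$ defines a lift of $\bar\varphi$
to $Q_g$. Hence $H_d(Q_g)\to H_d(Y)$ is nonzero, and $g$ is untwisted. Now
apply Theorem \ref{main.thm}.
\end{proof}

In (b), the manifold $X'$ may depend on $g$ and need not be a product of
spheres. For example, (b) holds if $X'$ carries a circle action which
commutes with $G$ and contains $g$.

\begin{ex}
If the action of $G$ extends to a torus containing $G$, then every element
satisfies (a). So Corollary \ref{geometric.cor} contains the case of the
rank conjecture that follows from \cite{ah}. This applies to the standard
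linear action of $(\Z/p)^k$ on a product of $k$ odd-dimensional spheres.
The bound in Theorem \ref{main.thm} is therefore attained for all $p$ and
$k$.
\end{ex}

\section{Further remarks}\label{remarks.sec}

\noindent(1) {\em Twisted elements do occur.}
The Hantzsche--Wendt manifold is the quotient of $(S^1)^3$ by a free action
of $(\Z/2)^2$, and its fundamental group has trivial center. By Lemma
\ref{image.lem}, only the identity is untwisted. For a general free action,
Theorem \ref{main.thm} says that the untwisted subgroup has index at least
$p^{r-k}$ in $G$. It does not bound that index from above.

\medskip

\noindent(2) {\em Other spaces, and the limit of the method.}
For simply connected $X$, the proof of Theorem \ref{main.thm} uses only the
estimate $\beta(\Omega X;n)=O(n^k)$. The theorem thus holds for every
closed simply connected manifold satisfying this estimate. By Bott's
computation of loop space homology \cite{bott}, this includes the compact
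simply connected Lie groups of rank $k$, at all primes.

In that generality the hypothesis cannot be dropped. The Lie group $G_2$
has rank $2$ and contains $(\Z/2)^3$, which acts freely on it by
translations. Each translation is homotopic to the identity, so the
equivariance required in Corollary \ref{geometric.cor}(a) is essential
there too. A proof of the full rank conjecture along these lines would have
to compare the components $L_\gamma Y$ by using more about spheres than the
growth of their loop space homology.

\end{document}
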